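\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand\isom{\overset\sim\rightarrow}
\newcommand\bZ{\mathbb Z}
\newcommand\bQ{\mathbb Q}
\newcommand\bC{\mathbb C}
\newcommand\bF{\mathbb F}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\p{\mathfrak p}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\inv{inv}
\DeclareMathOperator\cd{cd}
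\DeclareMathOperator\Cl{Cl}

\begin{document}

\title{Isomorphisms of Galois groups of number fields with two invertible primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_{K,S}$ be the Galois group of the maximal extension of a number field $K$ unramified outside a set of primes $S$. Shimizu showed, under a hypothesis on Dirichlet densities, that isomorphisms between such groups come from isomorphisms of fields. We prove this without any density hypothesis, and for many finite sets $S$. It is enough that the sets contain the archimedean primes and the primes above $2$ and one odd prime, or above two odd primes satisfying an explicit congruence, or above infinitely many prime numbers. For an arbitrary pair of prime numbers we prove a relative version, valid for all continuous homomorphisms. The results are unconditional.
\end{abstract}

\tableofcontents

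\setcounter{section}{-1}
\section{Introduction}

For a number field $K$ and a set $S$ of primes of $K$ containing the archimedean ones, let $K_S$ be the maximal extension of $K$ unramified outside $S$, and put $G_{K,S}=G(K_S/K)$. Let $P_{S,f}$ be the set of prime numbers that are invertible in the ring of $S$-integers.

When $S$ is the set of all primes, Neukirch \cite{Neukirch} and Uchida \cite{Uchida} proved that isomorphisms between these groups come from isomorphisms of fields. One wants to know how small $S$ may be (cf.\ \cite[(12.3.4)]{NSW}):

{\it For which $S_1$ and $S_2$ does every isomorphism $G_{K_1,S_1}\isom G_{K_2,S_2}$ come from a unique isomorphism between $K_{1,S_1}/K_1$ and $K_{2,S_2}/K_2$?}

Ivanov \cite{Ivanov2} recovered the field for certain sets of positive density. For finite $S$ with $\#P_{S,f}\ge2$, he showed in \cite{Ivanov} that recovering the decomposition groups is equivalent to recovering a cyclotomic character. Shimizu recovered this character for a large class of infinite sets \cite{Shimizu}. He then answered the question in \cite{Shimizu2}, his main assumption being that for every finite Galois subextension $L$ of $K_{1,S_1}/K_1$, the primes of $P_{S_1,f}$ that split completely in $L$ have positive upper density. Later work includes a mono-anabelian version in density one \cite{Mao-Wang} and results on other quotients of absolute Galois groups \cite{Shimizu3,Karshon-Shusterman,Shimizu4}. The extensions in these later results are ramified at infinitely many primes.

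Our main result is the following (Theorem \ref{main}).

{\it Assume that $P_{S_1,f}$ and $P_{S_2,f}$ each have at least two elements and are not disjoint. Assume that $P_{S_1,f}$ is infinite, or that $K_{1,S_1}$ contains a CM field $E$, Galois over $\bQ$, such that at least two primes above $P_{S_1,f}$ split in $E/E^+$. Then every isomorphism $G_{K_1,S_1}\isom G_{K_2,S_2}$ is induced by a unique isomorphism $K_{2,S_2}\isom K_{1,S_1}$ carrying $K_2$ onto $K_1$.}

The first alternative contains the main theorem of \cite{Shimizu2}. The second holds, for every number field, as soon as $P_{S_1,f}$ contains $2$ and an odd prime. It also holds for pairs such as $\{3,13\}$ and $\{5,11\}$. For an arbitrary pair we prove a relative statement, in which the homomorphism need not be injective or open (Theorem \ref{relative}).

{\it Let $p\ne l$ be in $P_{S,f}$, and let $K'$ be any number field. Every continuous homomorphism $G_{K'}\to G_{K,S}$ that commutes with the restriction maps to $G_{\bQ,\{p,l,\infty\}}$ is induced by a unique embedding $K_S\to\Qb$.}

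For open homomorphisms between solvably closed Galois groups, compare \cite{Hoshi} and \cite{OpenAI}. We do not settle the question when only one prime is invertible. We also do not settle its absolute form for finite sets of odd primes, such as $\{3,5\}$, for which we cannot construct the field $E$.

In \S1, we establish the local correspondence for arbitrary $S$. The criterion for a subgroup to be local is Ivanov's. The new point is to verify it, which we do by means of the module $\varprojlim_UH^2(U,\bZ/l^n)$.

In \S2, we give a criterion for the existence of field embeddings. Like \cite{Shimizu,Shimizu2}, it uses multiple $\bZ_l$-extensions. The role of density is taken over by the theorem of Waldschmidt and Roy on matrices of $p$-adic logarithms. We apply it to one Artin representation at a time, as is done for Leopoldt's defect in \cite{Maksoud} and, earlier, by Laurent. Waldschmidt's theorem was used on related questions by Takahashi and Shimizu; see the introduction of \cite{Shimizu4}. A proof of the weak $p$-adic Schanuel conjecture has been announced (loc.\ cit.), but we use neither this conjecture nor Leopoldt's.

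In \S3, we use Weil numbers to show that an isomorphism of Galois groups is field-theoretic on a large CM extension. In \S4, we spread this to all of $K_S$ and prove the two theorems. In \S5, we give explicit cases and applications.

In \S6, we refine a theorem of Chenevier and Clozel \cite{Chenevier-Clozel}: all local extensions at $l$ can be realized while the local extension at $p$ is kept under control. The proof adapts Lepage's construction \cite{Lepage}. This is what allows \S4 to work with only two primes.

\section*{Notations}
\begin{itemize}[leftmargin=*]
\item Number fields are subfields of $\Qb$, and $c\in G_\bQ$ is a complex conjugation. For a CM field $E$, $E^+$ is its maximal real subfield. Homomorphisms of profinite groups are continuous. The sets $S,S_1,S_2$ contain the archimedean primes.

\item $X$ is the set of nonarchimedean primes of $K_S$ above $S$, and $X_p$ is the subset of those above $p$. For $(K_i,S_i)$ we write $X_i$ and $X_{i,p}$. The set of primes of $\Qb$ above $p$ is $\widetilde X_p$. Decomposition and inertia groups are written $D_x$ and $I_x$.

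\item For a prime $x$ above $p$, $v_x$ is the valuation with $v_x(p)=1$. For a prime $v$ of a number field, $\ord_v$ is the valuation with value group $\bZ$. The primes above $p$ of an algebraic extension of $\bQ$ carry a probability measure. It gives mass $[L_v:\bQ_p]/[L:\bQ]$ to the set of primes above a prime $v$ of a subfield $L$ of finite degree.

\item When working at $p$, we fix an embedding $\Qb\subset\bC_p$, and $\log$ is the $p$-adic logarithm with $\log p=0$. For $M/\bQ$ Galois, $M_p=M\bQ_p$. A field is $p$-closed if it has no cyclic extension of degree $p$.

\item $Y(L)$ is the set of embeddings $L\to\Qb$. Each $y\in Y(L)$ induces a prime $\p(y)$ of $L$ above $p$. Functions on $Y(L)$ are also regarded as functions on $G_\bQ=Y(\Qb)$, and $G_\bQ$ acts on them by $(gk)(y)=k(g^{-1}y)$.

\item For a prime number $r$, $\chi_r$ is the $r$-adic cyclotomic character. The Kummer character of $a\ne0$ is
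$\xi_{r,a}(g)=(g(a^{1/r^n})/a^{1/r^n})_n\in\bZ_r(1)$, defined when $g$ fixes $a$ and $\mu_{r^\infty}$. Let $F$ be a number field and $\Lambda\subset F^*$ a finitely generated torsion-free subgroup. By Kummer theory, the resulting map $G_{F(\mu_{r^\infty})}\to\Hom(\Lambda,\bZ_r(1))$ has open image.

\item Let $K'$ be a number field and $\alpha:G_{K'}\to G_{K,S}$ a homomorphism. An \emph{$\alpha$-embedding} of a $G_{K,S}$-stable subfield $F\subset K_S$ is a $j\in Y(F)$ with $gj=j\alpha(g)$ for all $g\in G_{K'}$.

\item Let $p\in P_{S,f}$, and let $M\subset K_S$ be Galois over $\bQ$. We say that $\alpha$ is \emph{defined over $M$ at $p$} if $\alpha(g)|_M=g|_M$ for all $g$, and there is a measure-preserving map $f:\widetilde X_p\to X_p$ with $f(gy)=\alpha(g)f(y)$ and $f(y)|_M=y|_M$ for all $g$ and $y$.
\end{itemize}

\section{The local correspondence}

In this section $\#P_{S,f}\ge2$, $l\in P_{S,f}$ and $G=G_{K,S}$. A profinite group $H$ is of \emph{$l$-decomposition type} if it is a semidirect product $\bZ_l\rtimes\bZ_l$ with faithful action. We write $\chi_H:H\to\bZ_l^*$ for the action on the normal factor. We use the following known facts.
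\begin{itemize}
\item[(F1)] If $p\in P_{S,f}$ and $x\in X_p$, then $D_x$ is the full local Galois group (\cite[Th\'eor\`eme 5.1]{Chenevier-Clozel}, \cite[Corollary 2.6]{Ivanov}).
\item[(F2)] If $x\in X\setminus X_l$, the surjection from the local Galois group to $D_x$ has kernel of order prime to $l$. So an $l$-Sylow subgroup $H$ of $D_x$ is of $l$-decomposition type, with $\chi_H=\chi_l|_H$ \cite[Lemma 2.3]{Ivanov}.
\item[(F3)] A nontrivial closed subgroup of a group of $l$-decomposition type is either isomorphic to $\bZ_l$, or open and of $l$-decomposition type \cite[Lemma 2.2]{Ivanov}.
\item[(F4)] The absolute Galois group of an $l$-adic field has no closed subgroup of $l$-decomposition type \cite[Lemma 3.2]{Ivanov}.
\item[(F5)] If $U\subset G$ is open with totally imaginary fixed field $L$, then $\cd_lU\le2$, and the local invariants give an exact sequence
\[0\to\Cl_S(L)/l^n\to H^2(U,\mu_{l^n})\to(\bZ/l^n)[U\backslash X]\xrightarrow{\deg}\bZ/l^n\to0\]
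\cite[(8.3.11), (8.3.18)]{NSW}. By (F1) and (F2), the invariant of a class at $x$ vanishes if and only if its restriction to $U\cap D_x$ does.
\end{itemize}

\begin{lem}\label{inertia}
Let $x\in X\setminus X_l$, and let $g\ne1$ lie in an $l$-Sylow subgroup of $I_x$.
\begin{itemize}
\item[(i)] $g$ fixes no other point of $X\setminus X_l$.
\end{itemize}
Assume further that $x$ lies above some $p\in P_{S,f}$.
\begin{itemize}
\item[(ii)] $g$ fixes no point of $X_l$.
\item[(iii)] Let $M\subset K_S$ be Galois over $\bQ$ and contain all $l$-power roots of its $p$-units. Then $x|_M$ is the only prime of $M$ above $p$ fixed by $g$.
\end{itemize}
\end{lem}
\begin{proof}
By (F2), $g$ has infinite order. Moreover, for an $S$-unit $a$ fixed by $g$, we have $\xi_{l,a}(g)\ne0$ if and only if $v_x(a)\ne0$.

For (i) and (iii), suppose that $g$ fixes another prime $w$. Choose an $S$-unit $a$ with $v_x(a)\ne0=v_w(a)$; in (iii), take a $p$-unit of $M$. Replacing $g$ by a power, we may assume that it fixes $a$. Since $w$ splits completely in $\bQ(\mu_{l^\infty},a^{1/l^\infty})/\bQ(\mu_{l^\infty},a)$, we get $\xi_{l,a}(g)=0$. This is a contradiction.

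For (ii), suppose that $g\in D_w$ with $w\mid l$. Let $Z\subset\bQ_l$ be the decomposition field of $w$ in $\bQ_{\{p,l,\infty\}}/\bQ$. By (F1), (F2) and (F4), the corresponding decomposition group is not open. So $Z$ has infinite degree, and it contains a unit $u$ of infinite order. The map $a\mapsto\xi_{l,a}(g)$ is a continuous homomorphism $\bQ_l^*\to\bZ_l(1)$. It kills $u$, hence an open subgroup of $\bZ_l^*$, hence $p$. This contradicts $v_x(p)\ne0$.
\end{proof}

By (i), (F1) and (F4), a subgroup $H\subset G$ of $l$-decomposition type fixes at most one point of $X$. Applying this to open normal subgroups of $H$, we see that a point fixed by an open subgroup of $H$ is fixed by $H$. For finite $S$, part (i) of the next lemma is due to Ivanov \cite[\S3.3]{Ivanov}.

\begin{lem}\label{fixed}
Let $H\subset G$ be a closed subgroup of $l$-decomposition type.
\begin{itemize}
\item[(i)] If $\chi_l=\chi_H$ on an open subgroup of $H$, then $H$ fixes a point of $X$.
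\item[(ii)] If $H$ fixes $x\in X$ and is open in an $l$-Sylow subgroup of a closed subgroup $D\subset G$, then $D$ fixes $x$.
\end{itemize}
\end{lem}
\begin{proof}
(i) Shrink $H$ so that it fixes $\mu_{l^2}$ and $\chi_l|_H=\chi_H$. Then $H^2(H,\mu_{l^\infty})\simeq\bQ_l/\bZ_l$. Extend a nonzero class to an open subgroup of $G$ fixing $\mu_{l^2}$, and restrict it to the smaller open subgroups $U\supset H$. By (F5), the local invariants are jointly injective on $H^2(U,\mu_{l^\infty})$. So the points of $X$ with nonzero invariant form a nonempty compact set, which decreases with $U$. For $x$ in the intersection of these sets, the class is nonzero on $H\cap D_x$. By (F3), this subgroup is open in $H$.

(ii) For every small open normal subgroup $U\subset G$, the group $H\cap U$ is an $l$-Sylow subgroup of $D\cap U$. Its normalizer fixes $x$. The Frattini argument gives $D\subset UD_x$, and hence $D\subset D_x$.
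\end{proof}

Let $\cM_n$ be the subgroup of elements of degree $0$ in $\varprojlim_U(\bZ/l^n)[U\backslash X]$, with the inverse limit topology. Here $U$ runs over the open normal subgroups of $G$. The norm map from the Hilbert class field is zero on class groups. So (F5) gives an isomorphism of topological $G$-modules
\begin{equation}\label{dual}
\cM_n\simeq\Big(\varprojlim_{U,\ \mathrm{cor}}H^2(U,\bZ/l^n)\Big)\otimes\mu_{l^n},
\end{equation}
compatible with change of $n$.

\begin{lem}\label{vanish}
Let $H\subset G$ be of $l$-decomposition type. If $H$ fixes $x\in X$ and acts freely on $X\setminus\{x\}$, then the continuous cohomology group $H^1(H,\cM_1)$ vanishes.
\end{lem}
\begin{proof}
We have $\cM_1\simeq\varprojlim N_U$ as $H$-modules, where $N_U=\bF_l[U\backslash X]/\bF_l\cdot Ux$. The transition maps are surjective, so there is an exact sequence
\[0\to{\varprojlim}^1H^0(H,N_U)\to H^1(H,\cM_1)\to\varprojlim H^1(H,N_U)\to0 .\]
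Write $N_U=\bigoplus_vN_{U,v}$, according to the prime $v$ of $K$ below. By Shapiro's lemma, the transition maps on cohomology for $U'\subset U$ are sums of corestrictions between stabilizers $H_{z'}\subset H_z$. Here $z'\in U'\backslash X$ lies above $z\ne Ux$.

Fix $U$ and $v$. By freeness and compactness, for small $U'$ every such $H_{z'}$ with $z'\mid v$ lies in the Frattini subgroup of $H\cap U$, hence in that of $H_z$. Then corestriction vanishes in degree $0$. It also vanishes in degree $1$, where it is Poincar\'e dual to restriction. This proves that the right-hand term is zero.

Next, choose $U'$ with $(H\cap U)/(H\cap U')$ not cyclic. If $v$ is unramified in the fixed field of $U'$, then $H_{z'}$ has cyclic image in $G/U'$, so $H_{z'}\ne H_z$. Thus the transition map in degree $0$ vanishes for all but finitely many $v$. After shrinking $U'$, it vanishes for all $v$. Hence the left-hand term is zero too.
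\end{proof}

\begin{prop}\label{local}
Assume that $\#P_{S_i,f}\ge2$ for $i=1,2$ and that $P_{S_1,f}\cap P_{S_2,f}\ne\emptyset$. Let $\sigma:G_{K_1,S_1}\isom G_{K_2,S_2}$ be an isomorphism.
\begin{itemize}
\item[(i)] We have $[K_1:\bQ]=[K_2:\bQ]$ and $P_{S_1,f}=P_{S_2,f}$. Call this set $\Sigma$.
\item[(ii)] There is a unique bijection $X_1\to X_2$, $x\mapsto\sigma x$, with $\sigma(D_x)=D_{\sigma x}$. For $p\in\Sigma$ it maps $X_{1,p}$ onto $X_{2,p}$. At these primes $\sigma$ preserves inertia groups, Frobenius elements, cyclotomic characters, local degrees and residue degrees, at every finite level.
\item[(iii)] Let $p\ne l$ be in $\Sigma$. Then $\chi_l\circ\sigma=\chi_l$ on an open subgroup. Moreover, there is a single $u\in\bZ_l^*$ such that $\xi_{l,p}\circ\sigma=u\,\xi_{l,p}$ on $I_x$ for all $x\in X_{1,p}$.
\end{itemize}
\end{prop}
\begin{proof}
Identify the two groups by $\sigma$. Let $l\in P_{S_1,f}\cap P_{S_2,f}$ and put $\theta=(\chi_l\circ\sigma)/\chi_l$. By \eqref{dual}, there are compatible isomorphisms $\Phi:\cM_n(X_1)\to\cM_n(X_2)$ with $g\Phi=\theta(g)\Phi g$. Take $p\in P_{S_1,f}\setminus\{l\}$, $x\in X_{1,p}$ and an $l$-Sylow subgroup $H$ of $D_x$. We claim that $H$ fixes a point of $X_2$.

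Suppose first that $H$ acts freely on $X_1\setminus\{x\}$. Since $\theta\equiv1\bmod l$ on $H$, Lemma \ref{vanish} gives $H^1(H,\cM_1(X_2))=0$. So for $y\in X_2$ the cocycle $h\mapsto hy-y$ is a coboundary. Therefore $\varprojlim\bF_l[U\backslash X_2]$ has an $H$-invariant element of degree $1$. Its component above some prime $v$ of $K_2$ has nonzero degree. As $H$ is pro-$l$, it has a fixed point above $v$ in every $U\backslash X_2$. By compactness it has one in $X_2$.

Otherwise, some $g\ne1$ in $H$ fixes a point $w\ne x$ of $X_1$. By Lemma \ref{inertia}, $g\notin I_x$. The nonzero element $m=\Phi(x-w)$ of $\varprojlim_n\cM_n(X_2)$ satisfies $gm=\theta(g)m$. Its image in some $\bZ_l^{U\backslash X_2}$ is nonzero, and a power of $g$ acts trivially there. So $\theta(g)$ is a root of unity. The abelianization of $H$ has rank one, and $g$ has infinite order in it. Hence $\theta(H)$ is finite, and the claim follows from Lemma \ref{fixed}(i).

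Let $\sigma x\in X_2$ be the point fixed by $H$. It is not above $l$, by (F1) and (F4). Lemma \ref{fixed}(ii), applied on both sides, gives $D_x=D_{\sigma x}$. The abelianization of $D_x$ has $\bZ_p$-rank $[K_{1,x}:\bQ_p]+1$. So $\sigma x$ lies above $p$, and $[K_{1,x}:\bQ_p]\le[K_{2,\sigma x}:\bQ_p]$. The map $x\mapsto\sigma x$ is equivariant and injective. Summing over the primes of $K_1$ above $p$, we get $[K_1:\bQ]\le[K_2:\bQ]$. By symmetry, equality holds. Hence $p\in P_{S_2,f}$, and $X_{1,p}\to X_{2,p}$ is bijective. This proves (i).

We may now take for $l$ any element of $\Sigma$, so the bijection exists for every $p\in\Sigma$. The invariants listed in (ii) are preserved by every isomorphism of absolute Galois groups of $p$-adic fields \cite[\S3.1]{Ivanov}. In particular $\theta$ is unramified above $l$, so it has finite order by class field theory. Lemma \ref{fixed} now applies to all primes not above $l$, in both directions. This proves (ii).

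For $x\in X_{1,p}$, the module $\Hom(I_x,\bZ_l(1))$ is free of rank one, and ramification indices are preserved. So $\xi_{l,p}\circ\sigma=u_x\xi_{l,p}$ on $I_x$ for some $u_x\in\bZ_l^*$. Let $U\subset\ker\theta$ be a small open subgroup. The invariant map on
\[H^2(U\cap D_x,\mu_{l^n})=H^1\big(\hat\bZ,\Hom(U\cap I_x,\mu_{l^n})\big)\]
is normalized by the Frobenius element and the Kummer character of a uniformizer. Therefore $\inv_{\sigma x}=u_x^{-1}\inv_x$. Given $x'\ne x$ in $X_{1,p}$, take $U$ with $Ux\ne Ux'$. By (F5), there is a class with invariants $1$ and $-1$ at $Ux$ and $Ux'$, and $0$ elsewhere. Its invariants on $U\backslash X_2$ have sum zero. So $u_x\equiv u_{x'}\bmod l^n$ for all $n$.
\end{proof}

To $\sigma$ we attach the homomorphism
\[\alpha_\sigma:G_{K_2}\to G_{K_2,S_2}\xrightarrow{\sigma^{-1}}G_{K_1,S_1}\]
and, for $p\in\Sigma$, the map $f_\sigma:\widetilde X_p\to X_{2,p}\to X_{1,p}$. By (ii), $f_\sigma$ is equivariant and measure-preserving. The counterpart for homomorphisms is as follows.

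\begin{prop}\label{localhom}
Let $p\ne l$ be in $P_{S,f}$, and put $M=\bQ_{\{p,l,\infty\}}$. If $\alpha:G_{K'}\to G_{K,S}$ satisfies $\alpha(g)|_M=g|_M$ for all $g$, then $\alpha$ is defined over $M$ at $p$.
\end{prop}
\begin{proof}
Let $\{q,r\}=\{p,l\}$. Let $y\nmid r$ be a nonarchimedean prime of $\Qb$, and let $H$ be an $r$-Sylow subgroup of $D_y\subset G_{K'}$. Suppose that $\alpha|_H$ is injective. Then $\alpha(D_y)$ fixes a unique point $f(y)\in X$, by Lemma \ref{fixed}. Evaluating $\xi_{r,q}$ on a nontrivial commutator in $H$ shows that $f(y)\mid q$ if and only if $y\mid q$.

If $y\mid q$, then $H$ acts faithfully on $\bQ(\mu_{r^\infty},q^{1/r^\infty})\subset M$, so $\alpha|_H$ is injective. Thus $f$ is defined and equivariant on $\widetilde X_p$ and on $\widetilde X_l$. Lemma \ref{inertia}(iii) gives $f(y)|_M=y|_M$ there. Since $M_p=\Qb_p$ by (F1), the map $\alpha:D_y\to D_{f(y)}$ for $y\mid p$ is an inclusion of open subgroups of $G_{\bQ_p}$.

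Let $U\subset G$ be an open normal subgroup fixing $\mu_{l^2}$. Let $L$ and $L'$ be the fixed fields of $U$ and $\alpha^{-1}(U)$. For primes $v\ne v'$ of $L$ above $p$, take $\beta\in H^2(U,\mu_{l^n})$ with invariants $1$ and $-1$ at $v$ and $v'$, and $0$ elsewhere. We claim that $\alpha^*\beta$ has invariant $0$ at every $y\nmid p$. This is clear if $f(y)$ is defined, since then $f(y)\nmid p$. Otherwise, $\alpha$ maps an $l$-Sylow subgroup of $D_y\cap G_{L'}$ onto a proper quotient. This quotient is torsion-free by (F5), hence procyclic, and $\beta$ vanishes on it.

By reciprocity for $L'$, the number $\sum_{w\mapsto v}[L'_w:L_v]$ is therefore independent of $v$. This says that $f$ preserves the measure.
\end{proof}

\section{Logarithms and multiple $\bZ_l$-extensions}

Fix a prime number $p$. Put $\cA=\Qb^*\otimes_\bZ\Qb$, with $G_\bQ$ acting on the first factor. Extend $\log$ to a $\Qb$-linear map $\cA\to\bC_p$. We use two results of transcendence theory. The first is due to Brumer \cite{Brumer}. The second is due to Waldschmidt \cite[Th\'eor\`eme 2.1.p]{Waldschmidt} and Roy \cite[Corollary 1]{Roy}. Both are recalled in \cite[\S2]{Maksoud}.

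\begin{theorem}\label{trans}
(i) The kernel of $\log:\cA\to\bC_p$ is $p\otimes\Qb$.

(ii) Let $B\ne0$ and $\Gamma$ be finite-dimensional $\Qb$-vector spaces with a bilinear pairing $B\times\Gamma\to\log\cA$. For a subspace $A\subset B$, let $\nu(A)$ be the codimension of $A^\perp$ in $\Gamma$. Put $\vartheta=\min_{A\ne0}\nu(A)/\dim A$. Then the matrix of the pairing has rank at least $\frac{\vartheta}{1+\vartheta}\dim B$ over $\bC_p$.
\end{theorem}

\begin{cor}\label{many}
In (ii), allow $\Gamma$ to have any dimension. Let $B_0$ be the subspace of those $k\in B$ for which $\langle k,\Gamma\rangle$ has finite dimension over $\Qb$. Then every element of $B\otimes\bC_p$ that annihilates $\Gamma$ lies in $B_0\otimes\bC_p$.
\end{cor}
\begin{proof}
Replacing $(B,\Gamma)$ by $(B/B_0,B_0^\perp)$, we may assume that $B_0=0$ and $d=\dim B>0$. For finite-dimensional $\Gamma'\subset\Gamma$, the set of $k$ with $\dim\langle k,\Gamma'\rangle<d^2$ is Zariski closed. These sets decrease to $\{0\}$, so one of them equals $\{0\}$. For this $\Gamma'$ we have $\vartheta\ge d$, and the rank exceeds $d-1$.
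\end{proof}

Let $L$ be a number field. For $k:Y(L)\to\Qb$ and $\pi\in L^*$, put
\[[k,\pi]=\sum_{y\in Y(L)}y(\pi)\otimes k(y)\in\cA,\]
and extend this linearly to $\pi\in L^*\otimes\Qb$. Then $g[k,\pi]=[gk,\pi]$ for $g\in G_\bQ$. Let $C\subset\Qb^{Y(L)}$ be a $G_\bQ$-submodule without nonzero invariants, and let $m\ge1$. By the equivariant form of Dirichlet's unit theorem,
\begin{equation}\label{units}
\dim\operatorname{Im}\big(\cO_L[1/m]^*\otimes\Qb\to\Hom_{G_\bQ}(C,\cA)\big)=\dim C^{c}+\sum_{q\mid m}\dim C^{G_{\bQ_q}} .
\end{equation}

Let $\Psi:G_L\to\bC_p$ be a homomorphism. Under local reciprocity, its component at a nonarchimedean prime $v$ has a unique expression
\[a\mapsto\sum_{\p(y)=v}k(y)\log y(a)+t_v\ord_v(a)\qquad(a\in L_v^*).\]
We call $k:Y(L)\to\bC_p$ the \emph{weight} of $\Psi$. Global reciprocity says that
\begin{equation}\label{rec}
\sum_yk(y)\log y(\pi)=-\sum_vt_v\ord_v(\pi)\qquad(\pi\in L^*).
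\end{equation}
By class field theory, $\Psi\mapsto k$ is a bijection onto the set of functions for which the left-hand side vanishes on $\cO_L^*$. It is compatible with conjugation and with restriction to open subgroups.

Let $F$ be a totally imaginary number field of degree $d$, and let $N\supset F$ be a finite Galois extension of $\bQ$. For a character $\psi$ of $G_F$ and $j\in Y(F)$, let $\psi^j$ be the restriction to $G_N$ of the corresponding character of $G_{jF}$. The next lemma is a quantitative form of the faithfulness result in \cite{Shimizu2}.

\begin{lem}\label{separate}
Let $l$ be a prime number and $j\ne j'$. The map $\psi\mapsto\psi^j-\psi^{j'}$ on $\Hom(G_F,\bZ_l)$ has rank at least $d/4$.
\end{lem}
\begin{proof}
We may assume that $j$ is the inclusion. Let $F_0$ be the subfield on which $j'=j$; its degree $d_0$ is at most $d/2$. Extend scalars to $\bC_l$ and use $l$-adic weights. If $\psi^j=\psi^{j'}$, the weight of $\psi$ is constant on the fibres of $Y(F)\to Y(F_0)$.

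The functions with sum zero on each fibre form a space of dimension $d-d_0$, and they kill the units of $F_0$. The rank of $\cO_F^*/\cO_{F_0}^*$ is at most $(d-d_0)/2$. So this space contains a space of weights of dimension at least $(d-d_0)/2\ge d/4$. Our map is injective on it.
\end{proof}

Now let $\alpha:G_{K'}\to G_{K,S}$ be a homomorphism and $l\in P_{S,f}$. Assume that $F\subset K_S$ is stable under $G_{K,S}$. Choose $N\supset K'$ so large that $\alpha(G_N)$ fixes $F$. Every $\bZ_l$-extension of $F$ lies in $K_S$. So $\psi^\alpha=\psi\circ\alpha$ is a character of $G_N$ for each $\psi\in\Hom(G_F,\bZ_l)$.

\begin{lem}\label{criterion}
(i) $K_S$ has at most one $\alpha$-embedding.

(ii) Let $\cH\subset\Hom(G_F,\bZ_l)$ be a submodule of corank less than $d/8$. Assume that $F$ has no $\alpha$-embedding. Then there are $\psi\in\cH$ and $\zeta\in\mu_{l^\infty}$ such that, for $\eta=\zeta^\psi$, the $d+1$ characters $\eta^\alpha$ and $\eta^j$ $(j\in Y(F))$ are distinct.
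\end{lem}
\begin{proof}
(i) An $\alpha$-embedding $j$ of $K_S$ satisfies $\psi^j=\psi^\alpha$ for all $\psi$. By Lemma \ref{separate}, this determines $j|_F$, for every $F$ as above.

(ii) Suppose that for some $j$ we have $\psi^\alpha=\psi^j$ on $\cH$. Let $g\in G_{K'}$. Conjugating by $g$, we get $\psi^{gj}=\psi^{j\alpha(g)}$ whenever $\psi$ and its conjugate by $\alpha(g)$ both lie in $\cH$. These $\psi$ form a submodule of corank less than $d/4$. So $gj=j\alpha(g)$ by Lemma \ref{separate}, contrary to the assumption.

Hence all the maps $\psi^\alpha-\psi^j$ and $\psi^j-\psi^{j'}$ $(j\ne j')$ are nonzero on $\cH$. Take $\psi$ outside their kernels and $\zeta$ of large order.
\end{proof}

For such an $\eta$, let $F_\eta/F$ be the cyclic extension that it defines, and put
\[B_\eta=\{k:Y(F_\eta)\to\Qb\mid k(yh)=\eta(h)k(y)\text{ for }h\in G(F_\eta/F)\}.\]

\begin{lem}\label{module}
(i) $B_\eta$ is an irreducible $G_\bQ$-module of dimension $d$, and $\dim B_\eta^c=d/2$. If some prime of $F$ above $q$ splits completely in $F_\eta$, then $B_\eta^{G_{\bQ_q}}\ne0$.

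(ii) The weights in $B_\eta\otimes\bC_p$ form a subspace of dimension at least $d/2$.

(iii) Let $L'$ be a number field, and let $k':Y(L')\to\Qb$ satisfy $k'(yh)=\eta^\alpha(h)k'(y)$ for $y\in G_\bQ$ and $h\in G_N$. Suppose that $k\in B_\eta$ and $\log[k,\pi]=\log[k',\pi']$. Then $[k,\pi]=0$. If $\sum_yk'(y)=0$, then also $[k',\pi']=0$.
\end{lem}
\begin{proof}
The module $B_\eta$ is induced from $\eta^{-1}$. It is a sum of $d$ lines, on which $G_N$ acts by the distinct characters $(\eta^j)^{-1}$, and $c$ fixes none of these lines. This gives (i). Part (ii) then follows from \eqref{units}.

For (iii), note that $G_N$ acts on the module generated by $k'$ through conjugates of $(\eta^\alpha)^{-1}$. So this module does not contain $B_\eta$. It has no nonzero invariants if $\sum_yk'(y)=0$. By Theorem \ref{trans}(i), $[k,\pi]-[k',\pi']$ is $G_\bQ$-invariant. It remains to take isotypic components.
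\end{proof}

\section{Weil numbers}

In this section $\sigma$ and $\Sigma$ are as in Proposition \ref{local}. We assume that $K_{1,S_1}$ contains a CM field $E$, Galois over $\bQ$, such that at least two primes of $E^+$ above $\Sigma$ split in $E$. Let $p\in\Sigma$ lie below one of them, and let $l\in\Sigma\setminus\{p\}$.

Let $\cF\subset K_{1,S_1}$ be the union of the CM fields that contain $E$ and are unramified over $E$ outside $\Sigma$. It is Galois over $\bQ$, and $c$ is central in $\cG=G(\cF/\bQ)$. Let $\overline X$ be the set of primes of $\cF$ above $p$. The element $c$ has no fixed point on $\overline X$. Let $x\in\overline X$ be induced by $\Qb\subset\bC_p$, and let $D\subset\cG$ be its decomposition group.

By a \emph{Weil number} we mean a $p$-unit $a\in\cF$ with $a\cdot ca=1$. An algebraic number all of whose conjugates have absolute value $1$ lies in a CM field. So $\cF$ contains all $p$-power and $l$-power roots of Weil numbers. Let $W$ be the group of Weil numbers tensored with $\bQ$. Valuations identify $W$ with the space of locally constant functions $\phi:\overline X\to\bQ$ with $c\phi=-\phi$. Let $\cN\subset D$ be the kernel of the action of $\cG$ on $\overline X$, and put
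\[M=\cF^{\cN}.\]

Below, $F$ denotes a finite Galois extension of $\bQ$ with $E\subset F\subset\cF$, and $v=x|_F$. Let $\Lambda$ be the group of $m$-th powers of the Weil numbers of $F$, and let $\Lambda_0\subset\Lambda$ be the kernel of $v_x$. We choose $m$ so that $\Lambda$ is torsion-free and $\Lambda_0$ consists of principal units at $v$.

\begin{lem}\label{regular}
(i) $\overline X$ is infinite.

(ii) Let $D'\supset\cN$ be an open normal subgroup of $D$. Then $W^{D'}$ contains arbitrarily many copies of the regular representation of $D/D'$.

(iii) $M$ contains $\mu_{p^\infty}$ and $\mu_{l^\infty}$.
\end{lem}
\begin{proof}
(i) Since two primes split, there is a $\Sigma$-unit $a\in E$ of infinite order with $a\cdot ca=1$ and $v_x(a)=0$. The field $E(\mu_{l^\infty},a^{1/l^\infty})\subset\cF$ is an infinite extension of $E(\mu_{l^\infty})$ in which $x$ splits completely.

(ii) Take $F$ so large that every element of $D$ fixing all primes of $F$ above $p$ lies in $D'$, and that some prime $v'\ne v$ of $F$ lies above $v|_E$. Suppose that $h\in D$ acts on $\Lambda_0$ by a scalar. This scalar is $\pm1$. It is not $-1$, because $h$ fixes $v|_E$ and so cannot map $v'$ to $cv'$. Hence $h\in D'$.

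For $x'\in\overline X$ above $v$ and $a\in\Lambda_0$, there is a unique $l^n$-th root $s_{x',n}(a)$ of $a$ congruent to $1$ modulo $x'$. Define $\delta(x')\in\Hom(\Lambda_0,\bZ_l(1))$ by
\[\delta(x')(a)=\big(s_{x',n}(a)/s_{x,n}(a)\big)_n .\]
The map $\delta$ is $D$-equivariant. If $g$ fixes $F(\mu_{l^\infty})$, then $\delta(gx)$ is the Kummer image of $g$. So we can choose such a $g$ for which $\delta(gx)$ is nonzero and is not an eigenvector of any element of $D$ acting non-scalarly on $\Lambda_0$.

The points $g^{l^i}x$ $(i\ge0)$ then lie in distinct $D$-orbits, and their stabilizers in $D$ are contained in $D'$. These orbits lie above $v$, so they are disjoint from their images under $c$. Hence $W$ surjects onto the space of locally constant functions on any finite union of them. Taking $D'$-invariants gives (ii).

(iii) Let $r\in\{p,l\}$, and suppose that $\chi_r(h)\ne1$ for some $h\in\cN$. If $g$ fixes $F(\mu_{r^\infty})$, the Kummer image of $hgh^{-1}g^{-1}\in\cN$ is $\chi_r(h)-1$ times that of $g$. So the elements of $D$ fixing $F(\mu_{r^\infty})$ have open image in $\Hom(\Lambda^D,\bZ_r(1))$. This image has rank at most $2$, since $\Lambda^D\subset\bQ_p^*$. For large $F$, this contradicts (ii).
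\end{proof}

\begin{lem}\label{closed}
The field $M_p$ is $p$-closed.
\end{lem}
\begin{proof}
Let $\kappa\subset M_p$ be finite and Galois over $\bQ_p$, corresponding to $D'\subset D$. Every element of $W^{D'}$ has a nonzero multiple represented by a Weil number in $\kappa$.

By Lemma \ref{regular}(iii), Kummer characters give a $\cG$-equivariant map $\xi:W\to\Hom(\cN,\bQ_p(1))$. The $\bQ_p$-span of $\xi(W^{D'})$ is finite-dimensional, because the pro-$p$ completion of $\kappa^*$ is finitely generated. Write $W=\bigoplus W_\rho$ as the sum of its isotypic components under $\cG$. There are infinitely many of them, and each has finite dimension. The $\bQ_p$-spans of the $\xi(W_\rho)$ have no constituents in common, so their sum is direct. Hence $\xi$ kills $W_\rho^{D'}$ for all but finitely many $\rho$.

Let $\Gamma_1$ be the sum of these $W_\rho^{D'}$, and let $\Gamma\subset\Gamma_1$ be the kernel of $v_x$. Each $W_\rho$ contains a function that does not vanish at $x$. Averaging it over $D$, we see that $\Gamma\ne\Gamma_1$.

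Pair $\Qb[D/D']$ with $\Gamma\otimes\Qb$ by $\langle k,a\rangle=\log(ka)$. The space $\Gamma$ has finite codimension in $W^{D'}$. By Lemma \ref{regular}(ii) and Theorem \ref{trans}(i), we have $B_0=0$ in Corollary \ref{many}. Every $\bQ_p$-linear form on $\kappa$ is a $\bC_p$-linear combination of the elements of $D/D'=G(\kappa/\bQ_p)$. It follows that $\log\Gamma$ spans $\kappa$ over $\bQ_p$.

For $h\in G_{M_p}$, the continuous homomorphism $a\mapsto\xi_{p,a}(h)$ on $\kappa^*$ kills $\Gamma_1$. By what we have shown, it is zero. So every element of $M_p$ is a $p$-th power in $M_p$. Since $\mu_p\subset M_p$, the lemma follows.
\end{proof}

Put $\alpha=\alpha_\sigma$ and $f=f_\sigma$. Given $F$, choose a finite Galois extension $N$ of $\bQ$ containing $FK_2$, such that $\alpha(G_N)$ fixes $F$ and $\chi_l\circ\alpha=\chi_l$ on $G_N$. We extend $a\mapsto\xi_{l,a}$ linearly to $\Lambda\otimes\bZ_l$.

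\begin{lem}\label{conjugate}
For each $a\in\Lambda_0\otimes\bZ_l$, there are $j\in G(F/\bQ)$ and $t\in\bZ_l^*$ with $\xi_{l,a}\circ\alpha=t\,\xi_{l,ja}$ on $G_{N(\mu_{l^\infty})}$.
\end{lem}
\begin{proof}
Modulo $l^n$, $\xi_{l,a}$ is given by a character $\eta:G_{F(\mu_{l^n})}\to\mu_{l^n}$. By compactness, it suffices to show that the restrictions of $\eta$ and $\eta\circ\alpha$ to $G_{N(\mu_{l^n})}$ are conjugate under $G_\bQ$.

Let $F'\subset\cF$ be the field defined by $\eta$. Put $\Delta=G(F'/F(\mu_{l^n}))$ and $v'=x|_{F'}$. The primes $hv'$ and $chv'$ $(h\in\Delta)$ are all distinct, because $\Lambda_0$ consists of principal units at $v$. On the primes of $F'$ above $p$, define a function $\phi$ by
\[\phi(hv')=\eta(h),\qquad\phi(chv')=-\eta(h),\]
and by $\phi=0$ elsewhere. Define $\phi'$ in the same way from $\eta^{-1}$.

Put $L_1=F'K_1$, and let $L_2$ correspond to $L_1$ under $\sigma$. By Proposition \ref{local}, we can regard $\phi$ and $\phi'$ as functions on the primes of either $L_i$ above $p$. Define $k_i:Y(L_i)\to\Qb$ by $k_i(y)=\phi(\p(y))$.

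The function $k_1$ comes from an odd function on the embeddings of a CM field. So it kills the units, and it is the weight of a character $\Psi$ of $G_{L_1}$. At $w\mid p$, this character is the sum of $-\phi(w)\log\chi_p$ and an unramified character. By Proposition \ref{local}(ii), $\Psi\circ\sigma^{-1}$ has weight $k_2$ and the same coefficients $t_w$ for $w\mid p$.

Choose $\pi_i\in\cO_{L_i}[1/p]^*\otimes\Qb$ with $v_w(\pi_i)=\phi'(w)$ for all $w\mid p$. By \eqref{rec}, $\log[k_1,\pi_1]=\log[k_2,\pi_2]$. The valuation of $\bC_p$, extended linearly to $\cA$, takes on $[k_i,\pi_i]$ the value
\[\sum_{w\mid p}[L_{i,w}:\bQ_p]\,\phi(w)\phi'(w).\]
This is a positive integer independent of $i$. By Theorem \ref{trans}(i), $[k_1,\pi_1]=[k_2,\pi_2]\ne0$.

So the $G_\bQ$-modules generated by $k_1$ and $k_2$ have a common constituent. The group $G_{N(\mu_{l^n})}$ acts on the first through conjugates of $\eta$, and on the second through conjugates of $\eta\circ\alpha$. The assertion follows.
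\end{proof}

\begin{prop}\label{seed}
After transporting $(K_2,S_2,\sigma)$ by a suitable element of $G_\bQ$, the homomorphism $\alpha_\sigma$ is defined over $M$ at $p$.
\end{prop}
\begin{proof}
Fix $F$. For each $j$, the condition that $\xi_{l,a}\circ\alpha$ and $\xi_{l,ja}$ be linearly dependent is Zariski closed in $a$. By Lemma \ref{conjugate}, one $j$ satisfies it for all $a\in\Lambda_0\otimes\bZ_l$. The map $a\mapsto\xi_{l,ja}$ is injective, so the factor of proportionality is independent of $a$.

Restrict this identity to the inertia group of $y\in\widetilde X_p$, where $\xi_{l,b}=v_y(b)\xi_{l,p}$. By Proposition \ref{local}(iii), there is a constant $t'$ such that
\[v_{f(y)}(a)=t'v_y(ja)\qquad(a\in\Lambda_0,\ y\in\widetilde X_p).\]
Apply this to elements $a$ whose divisor is a multiple of $w-cw$, for primes $w\ne v,cv$ of $F$. We find $t'=\pm1$. After replacing $j$ by $cj$ if necessary, we obtain
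\begin{equation}\label{match}
y|_F=j(f(y)|_F)
\end{equation}
whenever $f(y)|_F\ne v,cv$.

By Lemma \ref{regular}(i), the measure of the excluded set tends to $0$ as $F$ grows. Apply this to larger and larger fields and restrict to the given $F$. Since $G(F/\bQ)$ is finite, for some $j$ the equality \eqref{match} fails only on a set of measure zero. This set is open, hence empty. By compactness, a single $j\in G_\bQ$ satisfies \eqref{match} for all $F$ and $y$.

After transport by $j^{-1}$, we have $f(y)|_\cF=y|_\cF$. Then $g$ and $\alpha(g)$ act in the same way on $\overline X$, so they agree on $M$.
\end{proof}

\section{Isomorphisms of fields}

The following proposition passes from local information at $p$ to a global embedding. In its proof the units alone give $\vartheta\ge1$, which is just too weak. The $p$-units make the inequality strict.

\begin{prop}\label{spread}
Let $p\ne l$ be in $P_{S,f}$. Let $M\subset K_S$ be Galois over $\bQ$, with $\mu_{p^\infty}\subset M$ and $M_p$ $p$-closed. Let $M^\sharp$ be the field of elements of $K_S$ all of whose conjugates over $\bQ$ lie in $M_p$. If $\alpha:G_{K'}\to G_{K,S}$ is defined over $M$ at $p$, then $M^\sharp$ has an $\alpha$-embedding.
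\end{prop}
\begin{proof}
By compactness, it suffices to treat a $G_{K,S}$-stable number field $F\subset M^\sharp$ containing $\mu_{p^5}$. Put $d=[F:\bQ]$, and suppose that $F$ has no $\alpha$-embedding. There are at most $d/16$ primes of $F$ above $p$. So Lemma \ref{criterion} applies to the module $\cH$ of characters that vanish on their Frobenius elements. We obtain $\eta$ such that all primes above $p$ split completely in $F_\eta/F$. In particular $F_\eta\subset M^\sharp$. Put $B=B_\eta$, and choose a number field $L'\supset N$ such that $\alpha(G_{L'})$ fixes $F_\eta$.

\emph{Step 1: comparison of weights.} For $y\in G_\bQ$, there is a $z\in Y(K_S)$ with $\p(z)=f(\p(y))$ and $z|_M=y|_M$. It is unique up to $G_{M_p}$, so $b(y)=z|_{M^\sharp}$ is well defined. We have
\[b(eyg)=e\,b(y)\,\alpha(g)\qquad(e\in G_{\bQ_p},\ g\in G_{K'}).\]
So $b$ induces a $G_{\bQ_p}$-equivariant map $Y(L')\to Y(F_\eta)$, and a map $w\mapsto v$ on primes above $p$. Since $f$ preserves the measure, all fibres of $Y(L')\to Y(F_\eta)$ have the same size.

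Let $h\in G_{L'}$ fix $\p(y)$. The elements $yhy^{-1}$ and $z\alpha(h)z^{-1}$ of $G_{\bQ_p}$ agree on $M$, hence on $M_p$. Therefore $y$ and $z$ identify $F_{\eta,v}$ with a subfield of $L'_w$.

Let $\Psi:G_{F_\eta}\to\bC_p$ have weight $k$. Its component at $v$ factors through $G(M_p/F_{\eta,v})$, because $M_p$ is $p$-closed. So the component of $\Psi\circ\alpha$ at $w$ is the composite of that component with the norm from $L'_w$. Thus $\Psi\circ\alpha$ has weight $k\circ b$ and coefficients $t_w=f_{w/v}t_v$, where $f_{w/v}$ is the residue degree.

\emph{Step 2: an upper bound for a rank.} Let $\Gamma$ be the space of pairs
\[(\pi,\pi')\in(\cO_{F_\eta}[1/p]^*\otimes\Qb)\times(\cO_{L'}[1/p]^*\otimes\Qb)\]
with $\ord_v\pi=\sum_{w\mapsto v}f_{w/v}\ord_w\pi'$ for all $v\mid p$. Pair $B$ with $\Gamma$ by
\[\langle k,(\pi,\pi')\rangle=\log[k,\pi]-\log[k\circ b,\pi'].\]
By Step 1 and \eqref{rec}, every weight in $B\otimes\bC_p$ annihilates $\Gamma$. By Lemma \ref{module}(ii), the pairing has rank at most $d/2$.

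\emph{Step 3: a lower bound.} Let $A\subset B$ be a nonzero subspace, and let $C$ be the $G_\bQ$-module generated by the $k\circ b$ with $k\in A$. These functions have sum zero, so $C$ has no nonzero invariants. By Lemma \ref{module}(i) and (iii), $A^\perp$ is the kernel of
\[\Gamma\to\Hom_{G_\bQ}(B,\cA)\oplus\Hom_{G_\bQ}(C,\cA).\]
Every $\pi$ occurs in some pair of $\Gamma$, and $\Gamma$ contains $(0,\pi')$ for all units $\pi'$. So \eqref{units} and Lemma \ref{module}(i) give
\[\nu(A)\ge d/2+1+\dim C^c.\]

Fix a primitive $p^2$-th root of unity $\zeta$, and a set $\Theta$ of representatives of these roots modulo inversion. Let $B^+\subset B$ consist of the functions supported on $\{z\mid z(\zeta)\in\Theta\}$. It has dimension $d/2$. Since $b(y)(\zeta)=y(\zeta)$, the functions $k\circ b$ and $c(k\circ b)$ have disjoint supports for $k\in B^+$. Hence $k\mapsto(1+c)(k\circ b)$ embeds $A\cap B^+$ in $C^c$, and $\dim C^c\ge\dim A-d/2$.

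It follows that $\nu(A)>\dim A$ for every $A\ne0$. By Theorem \ref{trans}(ii), the pairing has rank greater than $d/2$. This contradicts Step 2.
\end{proof}

\begin{theorem}\label{relative}
Let $p\ne l$ be in $P_{S,f}$, and let $K'$ be a number field. Let $\alpha:G_{K'}\to G_{K,S}$ be a homomorphism that commutes with the restriction maps to $G_{\bQ,\{p,l,\infty\}}$. Then there is a unique embedding $j:K_S\to\Qb$ with $gj=j\alpha(g)$ for all $g\in G_{K'}$. In particular, $j(K)\subset K'$ and $\alpha$ has open image.
\end{theorem}
\begin{proof}
Put $M=\bQ_{\{p,l,\infty\}}$. By (F1), $M_p=\Qb_p$, so $M^\sharp=K_S$. Existence follows from Propositions \ref{localhom} and \ref{spread}, and uniqueness from Lemma \ref{criterion}(i).
\end{proof}

\begin{prop}\label{infinite}
Let $\sigma$ and $\Sigma$ be as in Proposition \ref{local}. If $\Sigma$ is infinite, then $K_{1,S_1}$ has an $\alpha_\sigma$-embedding.
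\end{prop}
\begin{proof}
Take $p\ne l$ in $\Sigma$. Suppose that some finite Galois subextension $F$ of $K_{1,S_1}/K_1$ has no $\alpha_\sigma$-embedding. We may assume that $\mu_{l^5}\subset F$. Choose primes $v_n$ of $F$ above distinct $q_n\in\Sigma\setminus\{p,l\}$ whose Frobenius elements converge in the Galois group of the maximal multiple $\bZ_l$-extension of $F$. The characters vanishing on the limit form a module $\cH$ of corank at most $1$. Lemma \ref{criterion} gives $\eta$ such that almost all $v_n$ split completely in $F_\eta$.

Put $L_1=F_\eta$, and let $L_2$ correspond to it. Let $B'$ be the space of $k':Y(L_2)\to\Qb$ with $k'(y\sigma(h))=\eta(h)k'(y)$ for $h\in G(F_\eta/F)$. Let $\Gamma$ be the space of pairs $(\pi_1,\pi_2)$, with $\pi_i\in L_i^*\otimes\Qb$, whose divisors lie above the $q_n$ and correspond under $\sigma$. Pair $B_\eta\oplus B'$ with $\Gamma$ by $\log[k,\pi_1]-\log[k',\pi_2]$.

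If $k\ne0$, this value determines the image of $\pi_1$ in $\Hom_{G_\bQ}(B_\eta,\cA)$, by Lemma \ref{module}. These images form a space of infinite dimension, by \eqref{units}. So $B_0\subset B'$ in Corollary \ref{many}.

On the other hand, there is a character $\Psi$ of $G_{L_1}$ with nonzero weight $k\in B_\eta\otimes\bC_p$. The weight $k'$ of $\Psi\circ\sigma^{-1}$ lies in $B'\otimes\bC_p$. By \eqref{rec} and Proposition \ref{local}(ii), $(k,k')$ annihilates $\Gamma$. This contradicts Corollary \ref{many}.
\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{main}
For $i=1,2$, let $K_i$ be a number field and $S_i$ a set of primes of $K_i$ containing the archimedean ones. Assume the following.
\begin{itemize}
\item[(a)] $\#P_{S_i,f}\ge2$ for $i=1,2$, and $P_{S_1,f}\cap P_{S_2,f}\ne\emptyset$.
\item[(b)] For one $i$, either $P_{S_i,f}$ is infinite, or $K_{i,S_i}$ contains a CM field $E$, Galois over $\bQ$, such that at least two primes of $E^+$ above $P_{S_i,f}$ split in $E$.
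\end{itemize}
Then for every isomorphism $\sigma:G_{K_1,S_1}\isom G_{K_2,S_2}$, there is a unique isomorphism $\tau:K_{2,S_2}\isom K_{1,S_1}$ with $\tau(K_2)=K_1$ and $\sigma(g)=\tau^{-1}g\tau$ for all $g$.
\end{theorem}
\begin{proof}
We may assume that $i=1$ in (b). We first show that $K_{1,S_1}$ has an $\alpha_\sigma$-embedding. Transport of $(K_2,S_2,\sigma)$ by an element of $G_\bQ$ does not affect this assertion. By Proposition \ref{infinite}, we may assume that we are in the situation of \S3. Let $p$, $l$ and $M$ be as there.

By Lemma \ref{regular}(iii), Lemma \ref{closed} and Proposition \ref{seed}, we can apply Proposition \ref{spread} to $M$. So $M^\sharp$ has an $\alpha_\sigma$-embedding.

Let $M'$ be the field of Proposition \ref{mumford} below. It is contained in $M^\sharp$, because $M_p$ is $p$-closed and contains $\mu_p$ and $\mu_{l^\infty}$. After transport, we may therefore assume that $\alpha_\sigma(g)|_{M'}=g|_{M'}$ for all $g$. By its definition, $M'$ contains $\mu_{l^\infty}$ and all $p$-power roots of its $l$-units. For $y\in\widetilde X_l$, the group $D_{f_\sigma(y)}=\alpha_\sigma(D_y)$ fixes $y|_{M'}$. Lemma \ref{inertia}(iii), with $p$ and $l$ exchanged, gives $f_\sigma(y)|_{M'}=y|_{M'}$. Thus $\alpha_\sigma$ is defined over $M'$ at $l$.

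By Proposition \ref{mumford}, $M'_l=\Qb_l$. A second application of Proposition \ref{spread}, now at $l$, gives an $\alpha_\sigma$-embedding $j$ of $K_{1,S_1}$.

The kernel of $\alpha_\sigma$ fixes the image of $j$. So $j$ maps into $K_{2,S_2}$, and $\sigma(g)j=jg$ for all $g$. It follows that $j(K_1)\subset K_2$, with equality by Proposition \ref{local}(i). No nontrivial element of $G_{K_2,S_2}$ fixes the image of $j$, so this image is $K_{2,S_2}$. Put $\tau=j^{-1}$. Uniqueness follows from Lemma \ref{criterion}(i).
\end{proof}

\section{Corollaries}

We first give cases of (b) that do not depend on the number field.

\begin{cor}\label{cases}
Assume (a). The conclusion of Theorem \ref{main} holds if $P_{S_1,f}$ contains one of the following:
\begin{itemize}
\item[(i)] $2$ and an odd prime $p$;
\item[(ii)] odd primes $p\ne l$ such that the order of $p$ modulo $l$ is odd and less than $(l-1)/2$;
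\item[(iii)] three primes congruent to $3$ modulo $4$.
\end{itemize}
\end{cor}
\begin{proof}
(i) The closed subgroup of $\bZ_2^*$ generated by $p$ is isomorphic to $\bZ_2$, so it does not contain $-1$. Hence, for large $n$, no prime of $E_0=\bQ(\mu_{2^n})$ above $p$ is fixed by $c$. Take a $p$-unit $a\in E_0$ of infinite order with $a\cdot ca=1$. The field $E_0(\mu_{p^\infty},a^{1/p^\infty})$ is a union of CM fields, and it has infinitely many primes above $2$. So there is a totally real number field $F$, unramified outside $2p$, with at least two primes above $2$.

The group $\cO_F[1/2p]^*$ modulo squares has dimension at least $[F:\bQ]+3$. So the totally positive classes form a subspace of dimension at least $3$. For a prime $v\mid p$, the group $F_v^*/F_v^{*2}$ has dimension $2$. Hence some totally positive $u\in\cO_F[1/2p]^*$ is a square in $F_v$ but not in $F$. The field $F(\sqrt u)$ is totally real, unramified outside $2p$, and has at least two primes above $p$. Take for $E$ the compositum of its Galois closure with $E_0$.

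(ii) Take $E=\bQ(\mu_l)$.

(iii) By quadratic reciprocity, for any two $q,r$ of the three primes, either $q$ splits in $\bQ(\sqrt{-r})$ or $r$ splits in $\bQ(\sqrt{-q})$. So at least two of the three primes split in one of these fields. Take for $E$ the compositum of the three fields.
\end{proof}

\begin{cor}\label{outer}
Assume (a) and (b). The isomorphisms $K_2\isom K_1$ that carry $S_2$ onto $S_1$ correspond bijectively to the isomorphisms $G_{K_1,S_1}\isom G_{K_2,S_2}$ modulo inner automorphisms.
\end{cor}
\begin{proof}
By (F1) and (F2), every nonarchimedean prime of $S_i$ ramifies in $K_{i,S_i}$. So every $\tau$ as in Theorem \ref{main} carries $S_2$ onto $S_1$. Conversely, an isomorphism $K_2\isom K_1$ with this property extends to such a $\tau$, uniquely up to $G_{K_2,S_2}$. As in \cite{Shimizu2}, it remains to divide the bijection of Theorem \ref{main} by the action of $G_{K_2,S_2}$.
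\end{proof}

\begin{cor}\label{inner}
Let $S$ be a set of primes of $\bQ$ containing $\infty$. Assume that $S$ is infinite, or contains one of the sets in Corollary \ref{cases}; for example, $S=\{2,3,\infty\}$. Then every isomorphism between open subgroups of $G_{\bQ,S}$ is conjugation by a unique element of $G_{\bQ,S}$. In particular, $G_{\bQ,S}\to\Aut(G_{\bQ,S})$ is bijective.
\end{cor}
\begin{proof}
Apply Theorem \ref{main} to the fixed fields of the two subgroups.
\end{proof}

\section{Appendix: Local extensions and Mumford curves}

Let $p\ne l$ be prime numbers. This section does not depend on the previous ones. In particular, it gives another proof of the theorem of Chenevier and Clozel used in (F1). The construction of components of positive genus in Step 3 is due to Lepage \cite[\S2]{Lepage}; see \cite{Mochizuki-Tsujimura} for a general theory. What we add is a choice of branch points that makes the curves totally degenerate at $p$.

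\begin{prop}\label{mumford}
Let $\cE$ be the maximal pro-$p$ extension of $\bQ_p(\mu_p,\mu_{l^\infty})$. Let $M'$ be the field of elements of $\bQ_{\{p,l,\infty\}}$ all of whose conjugates lie in $\cE$. Then $M'_l=\Qb_l$.
\end{prop}
\begin{proof}
Let $\epsilon$ be a primitive $p$-th root of unity. For $i\ge1$, put
\[u_i(x)=\prod_\zeta\frac{x-\zeta}{x-\epsilon\zeta}\in\bQ(\epsilon)(x),\]
where $\zeta$ runs over the primitive $l^i$-th roots of unity. Let $a_1,\dots,a_s$ be integers, not all divisible by $l$. Let $C$ be the smooth projective curve over $\bQ(\epsilon)$ defined by
\begin{equation}\label{curve}
z^{l^n}=\varphi(x),\qquad\varphi=u_1^{a_1}\cdots u_s^{a_s}.
\end{equation}
It is geometrically connected. Let $J$ be its Jacobian.

\emph{Step 1: $\bQ(\epsilon,J[p^\infty])\subset M'$.} Modulo any prime not dividing $pl$, the branch points stay distinct and the degree of the cover is invertible. So $C$ has good reduction there, and our field is unramified outside $pl$.

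At $p$, work over $\kappa_0=\bQ_p(\mu_p,\mu_{l^{n+s}})$. The various $\zeta$ are distinct in the residue field, while $\epsilon\zeta\equiv\zeta$. Take the semistable model of the $x$-line that has the standard central component and one tail for each $\zeta$, with coordinate $t=(x-\zeta)/(\epsilon\zeta-\zeta)$. The points $\zeta$ and $\epsilon\zeta$ specialize to distinct smooth points. The function $\varphi$ reduces to $1$ on the central component and to $(t/(t-1))^{a_i}$ on the tail. It is a unit at the nodes.

Since $l\ne p$, the normalization of this model in $C$ is semistable, and all components of its special fibre have genus $0$. Its nodes are given by $z\in\mu_{l^n}$, so they are rational. Every component contains a node. Hence Galois acts trivially on the dual graph, and $J$ has split toric reduction. By uniformization \cite{Bosch-Lutkebohmert}, $\kappa_0(J[p^\infty])$ is generated by $p$-power roots of elements of $\kappa_0$, so it lies in $\cE$. This holds for every choice of $\epsilon$, which proves the claim.

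\emph{Step 2: choice of the exponents.} Let $\kappa/\bQ_l$ be a finite Galois extension containing $\epsilon$. Put $m=l+1$, $s=m[\kappa:\bQ_l]$ and $\omega_i=u_i'/u_i$. For $x_0\in\kappa$ away from the poles, consider the $\bQ_l$-linear map
\[\bQ_l^s\to\kappa[t]/(t^m),\qquad(b_i)\mapsto\sum b_i\omega_i(x_0+t).\]
It is bijective if and only if
\[\det\big((e\omega_i)^{(r)}(x_e)\big)_{(e,r),\,i}\qquad(e\in G(\kappa/\bQ_l),\ 0\le r<m)\]
is nonzero at $x_e=e(x_0)$.

This determinant is a nonzero function of the independent variables $x_e$. Indeed, for each $e$ the functions $e\omega_i$ are linearly independent, because their sets of poles are disjoint. By the Wronskian criterion, vanishing to order $m$ at a general point $x_e$ imposes $m$ independent conditions on any given space of coefficient vectors of dimension at least $m$. So we can choose the $x_e$ one after another.

The points $(e(x_0))_e$ are Zariski dense. We may therefore choose $x_0$ with $\kappa=\bQ_l(x_0)$ for which the map is bijective. Then there is a vector $(b_i)\in\bZ_l^s\setminus l\bZ_l^s$ such that $\sum b_i\omega_i$ vanishes at $x_0$ to order exactly $m-1$. On a small disc,
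\[\Lambda(t)=\sum b_i\log\frac{u_i(x_0+t)}{u_i(x_0)}=\gamma t^m+O(t^{m+1}),\qquad\gamma\ne0 .\]

\emph{Step 3: a component of positive genus near $x_0$.} For large $n$, take $a_i\equiv b_i\bmod l^n$ in \eqref{curve}. Over a small disc around $x_0$ in $\bC_l$, independent of $n$, the cover is isomorphic to $z^{l^n}=\exp\Lambda(t)$. Let $\lambda=\zeta_l-1$, where $\zeta_l$ is a primitive $l$-th root of unity. Choose $\rho_n$ with $\gamma\rho_n^m=l^{n-1}\lambda^l$. Then $\rho_n\to0$.

On the disc $t=\rho_nT$, $|T|\le1$, we have
\[\exp(\Lambda/l^{n-1})=1+\lambda^l\big(T^m+R(T)\big),\]
where $R$ has supremum norm less than $1$. Over this disc, the cover is a disjoint union of copies of $z^l=\exp(\Lambda/l^{n-1})$. With $z=1+\lambda Z$, this equation reduces to $Z^l-Z=T^m$, a curve of genus $(l-1)(m-1)/2>0$. So the stable reduction of $C$ at $l$ has a component of positive genus lying over the Gauss point of the disc $|x-x_0|\le|\rho_n|$.

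\emph{Step 4: conclusion.} Let $h\in G_{\bQ_l}$ fix $M'$. By Step 1, it fixes $\epsilon$ and acts trivially on $H^1(C_{\Qb_l},\bQ_p)$. This group has a Galois-equivariant subquotient equal to the direct sum of the groups $H^1$ of the normalized components of the stable reduction. So $h$ preserves each component of positive genus. Therefore it preserves the disc of Step 3, that is, $|h(x_0)-x_0|\le|\rho_n|$. Letting $n\to\infty$, we get $h(x_0)=x_0$. Thus $\kappa\subset M'_l$.
\end{proof}

\end{document}
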